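\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\Cp{\mathbb C_p}
\def\Ot{\mathcal O}
\def\T{\mathbf T}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\B{\mathcal B}
\def\LL{\mathcal L}
\def\eps{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\title{The Limits of the Eigencurve at Infinite Slope.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Fix a prime $p$ and a positive integer $N$ prime to $p$. The points of the Coleman--Mazur eigencurve~\cite{CM} are the overconvergent eigenforms of tame level $N$ with non-zero $U$-eigenvalue. An analytic family of such forms cannot degenerate to a form killed by $U$. Buzzard and Calegari~\cite{BC} proved this for $p=2$ and $N=1$, Calegari~\cite{Cal} at integral weights, and Diao and Liu~\cite{DL} in general (see also \cite{Ye}, and \cite{Zhu} for Hilbert modular forms). A \emph{sequence} of finite slope eigenforms can degenerate, however. Prompted by Jochnowitz, Coleman and Stein~\cite{CS} took up the problem of describing the limits:

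\begin{quote}
Which eigenforms of infinite slope are $p$-adic limits of eigenforms of finite slope?
\end{quote}

They showed that tame twists of classical finite slope forms are limits. Using congruences of Hatada, they also showed that for $p=2$ the weight two newform of level $32$ is not a limit. They record a suggestion of Mazur, based on their computations, that the classical limits should become semistable over a tamely ramified extension of $\Q_p$.

We answer the question for every $p$, every $N$ and every integer weight. Buzzard and Calegari observed that a non-zero form in the kernel of $U$ is never $1/(p+1)$-overconvergent \cite[Lemma~6.13]{BC}. The limits turn out to be exactly the eigenforms for which this bound is sharp.

\begin{theorem}\label{main}
Let $k\in\Z$ and let $f=\sum_{p\nmid n}a_nq^n\in\Cp[[q]]$ with $a_1=1$. The following are equivalent.
\begin{itemize}
\item[(i)] There are normalised finite slope overconvergent eigenforms $f_i$ of tame level $N$, with weights tending to $k$ in weight space, such that $a_n(f_i)\to a_n$ for all $n$ prime to $p$.
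\item[(ii)] The same holds with the $f_i$ classical eigenforms on $\Gamma_1(N)$.
\item[(iii)] The series $f$ is an eigenform of weight $k$ and tame level $N$ which is $r$-overconvergent for every $r<1/(p+1)$.
\end{itemize}
The set of such $f$ is compact for the topology of coefficientwise convergence.
\end{theorem}

In (ii) one can take the weights to tend to infinity, and then suitable $p$-stabilisations of the $f_i$ converge to $f$ in every coefficient. For classical forms we deduce the following.

\begin{theorem}\label{classical}
Let $f$ be a newform on $\Gamma_1(N)\cap\Gamma_0(p^t)$.
\begin{itemize}
\item[(a)] If $t\le2$, then for every $m$ there is an eigenform $g$ on $\Gamma_1(N)$ with $a_n(g)\equiv a_n(f)\bmod p^m$ for all $n$ prime to $p$.
\item[(b)] If $t\ge3$, then $(a_n(f))_{p\nmid n}$ is not a limit of eigenvalue systems of finite slope eigenforms of tame level $N$. In particular the conclusion of (a) fails for large $m$.
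\end{itemize}
\end{theorem}

In weight at least two, $t\le 2$ is precisely the condition of tame semistability. Thus for forms with trivial character at $p$, Mazur's suggestion is correct and so is its converse. The theorem can also be read as a level lowering statement. Going back to Serre~\cite{Se}, one knows that $f$ is a limit of \emph{forms} of level $N$, whatever $t$ is. These are eigenforms only modulo a power of $p$; see~\cite{CKW} for the distinction. If one insists on true eigenforms, then $p^2$ can be removed from the level and $p^3$ cannot.

Our starting point is a quantitative form of the lemma of Buzzard and Calegari. Like them, we evaluate a form $f$ on the $p+1$ quotients of an elliptic curve with no canonical subgroup. We then take the Wronskian of these $p+1$ functions, as in the proofs of the Mason--Stothers theorem and of Cartan's second main theorem. The maximum principle bounds the Wronskian from above, and a theorem of Dwork and Robba bounds it from below. The result is an uncertainty principle for $f$ and $Uf$. It implies that a Hecke operator, since it commutes with $U$, cannot move the dominant term of a Laurent expansion very far. This forces the spectrum of the Hecke algebra to be totally disconnected, and such a spectrum is stable under small changes of weight.

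The difficulty is that the Wronskian loses a power of the degree of $f$. So the argument sees only forms of moderate degree, and even then only a subspace of small codimension. We get round this by showing that the norm of any Hecke operator is nearly attained on a subspace too large to be missed. We use neither Galois representations nor any information about slopes in proving Theorem~\ref{main}. We do not treat limiting weights other than $x\mapsto x^k$; in particular, we say nothing about classical limits with non-trivial character at $p$.

\section{Definitions}

Let $\Ot$ be the ring of integers of $\Cp$, with $v(p)=1$ and $|p|=1/p$. Logarithms are to base $p$. All radii are rational. Put
$$r_0=\frac1{p+1},\qquad r_1=\frac p{p+1},\qquad \delta=\frac12-r_0=r_1-\frac12 .$$
Fix $k\in\Z$. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend only on the data fixed in this section and, where one is named, on a compact interval $I$ of radii.

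Choose an odd prime $\ell\nmid Np$. Let $X/\Ot$ be the compactified moduli space of elliptic curves $E$ with an embedding $\mu_N\to E$ and a basis of $E[\ell]$. Forms of level $N$ are the sections on $X$ invariant under $\Delta=\GL_2(\F_\ell)$. Let $S$ be the number of supersingular points of the special fibre. At each such point $s$, identify the formal group with a fixed one whose endomorphisms are all defined over $\F_{p^2}$. Lubin--Tate theory then gives a coordinate $x_s$ on the residue disc of $s$, lifting the Hasse invariant up to a unit, and a trivialisation of $\omega$. Put $v(E)=\min\{v(x_s),1\}$ on this disc and $v(E)=0$ on the ordinary locus. For $0\le r<1$ let $X[r]$ be the locus $v(E)\le r$, and let $M[r]=H^0(X[r],\omega^k)$.

Write $e_{s,n}=x_s^{-n}$, and call $n$ its \emph{degree}. For $r>0$, a form $f\in M[r]$ has a Laurent expansion $\sum_{s,n}c_{s,n}e_{s,n}$ on the annuli $0<v(x_s)\le r$. For $0\le y\le r$ we put
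$$|f|_y=\sup_{s,n}|c_{s,n}|\,p^{ny},$$
and we call a term \emph{dominant at $y$} if it attains this supremum. The function $\log|f|_y$ is convex in $y$. Let $\LL_r$ be the Banach space of all Laurent series converging on the circles $v(x_s)=r$, with the norm $|\cdot|_r$. Let $V_j$ be the space of meromorphic sections of $\omega^k$ on $X_{\Cp}$ with poles only at the points $x_s=0$, of order at most $j$.

\begin{lemma}\label{basic}
There is an integer $\mu\ge0$ with the following properties.

(a) We have $\dim V_j=Sj+O(1)$. For $n>\mu$ there is $\phi_{s,n}\in V_n$ such that $\phi_{s,n}-e_{s,n}$ has coefficients in $\Ot$ and no terms of degree greater than $\mu$.

(b) If $0\ne f\in M[r]$, then $|f|_0$ is the supremum of $|f|$ on $X[0]$, and at each $y\in[0,r]$ some term of degree at least $-\mu$ is dominant.
\end{lemma}
\begin{proof}
Part (a) is Riemann--Roch. For (b), scale $f$ to have supremum $1$ on $X[0]$. Its reduction is a non-zero section of $\omega^k$ on the ordinary locus, whose expansions at the supersingular points are the reductions of those of $f$. For large $\mu$, such a section cannot vanish to order $\mu$ at all these points. This proves (b) for $y=0$, and the case $y>0$ follows.
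\end{proof}

Hence $|f|_y\le C|f|_{y'}$ for $y\le y'$, and $|\cdot|_r$ defines the topology of $M[r]$. If $f$ has no terms of degree in $[-\mu,i)$, then
\begin{equation}\label{vanish}
|f|_y\le p^{-i(y'-y)}|f|_{y'}\qquad(y\le y').
\end{equation}
If $f$ has level $N$, then $|f|_0=\sup_n|a_n(f)|$ by the $q$-expansion principle.

We recall the theory of the canonical subgroup \cite[Theorem~3.10.7]{Katz}, \cite[\S3]{Bu}. If $v(E)<r_1$, then $E$ has a canonical subgroup $H$, and $v(E/D)=v(E)/p$ for the other subgroups $D$ of order $p$. If $r_0<v(E)<r_1$ then $v(E/H)=1-v(E)$. If $v(E)\ge r_1$ then $v(E/D)=r_0$ for all $D$. Whenever $v(E)>r_0$, the canonical subgroup of $E/D$ is $E[p]/D$ for all $D$, and pullback by $\pi_D:E\to E/D$ multiplies the norm on $\omega$ by $p^{-v(E/D)}$. We have
$$Uf(E)=p^{-1}\sum_{D\ne H}\pi_D^*f(E/D).$$
The operator $V$ satisfies $\pi_D^*(Vf)(E/D)=f(E)$ for $D\neq H$, so $UV=1$. Both $U:M[r/p]\to M[r]$ and $V:M[r]\to M[r/p]$ are bounded, uniformly for $r<r_1$. Put $f^{[p]}=f-VUf$. In level $N$ its $q$-expansion is $\sum_{p\nmid n}a_n(f)q^n$.

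Finally, let $\T$ be the polynomial ring over $\Ot$ in symbols $T_n$ with $p\nmid n$. We let $t\in\T$ act on $M[r]$ and on $\LL_r$ by first averaging over $\Delta$ and then applying the Hecke operator of level $N$. This action commutes with $U$ and $V$.

\section{The $U$ operator on the supersingular discs}

In this section we prove the uncertainty principle.

\begin{prop}\label{uncertain}
Let $I\subset(r_0,r_1)$ be a compact interval, let $r\in I$, and let $0\ne f\in M[r]$. Put $J=2+\max\{0,\log(|f|_r/|f|_{r_0})\}$. Then either $|Uf|_{1-r}\ge c|f|_{r_0}$, or
\begin{equation}\label{long}
|f|_{r_0}^{p+1}\le J^C\,|f|_r\,|Uf|_{1-r}\,|f^{[p]}|_{(1-r)/p}^{p-1}.
\end{equation}
In both cases
\begin{equation}\label{short}
|f|_{r_0}^2\le J^C\,|f|_r\,|Uf|_{1-r}.
\end{equation}
\end{prop}

We need two lemmas. In the first, $\|\cdot\|$ is the Gauss norm.

\begin{lemma}\label{wronskian}
Let $u_0,\dots,u_p\in\Cp[[\xi]]$ have bounded coefficients, and let $n\ge1$ and $a>0$. Suppose that every combination $\sum b_iu_i$ has a coefficient of index at most $n$ and absolute value at least $a\max|b_i|$. Then the Wronskian $W$ of the $u_i$ satisfies $\|W\|\ge a^{p+1}n^{-p(p+1)}$.
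\end{lemma}
\begin{proof}
The $u_i$ are linearly independent, so there are unique meromorphic functions $G_{m,l}$ on the open unit disc with $u_i^{(m)}/m!=\sum_{l=0}^pG_{m,l}u_i^{(l)}$ for all $i$. The theorem of Dwork and Robba (\cite{DR}, \cite[Chapter~IV, \S3]{DGS}) states that $\|G_{m,l}\|\le\max\{1,m\}^p$. By the theory of elementary divisors, there are $m_0,\dots,m_p\le n$ such that $\det(u_i^{(m_j)}/m_j!)$ has absolute value at least $a^{p+1}$ at $\xi=0$. This determinant equals $W\det(G_{m_j,l})$.
\end{proof}

\begin{lemma}\label{cover}
Let $\B$ be the closed disc $v(x_s)\ge r_1$, with coordinate $\xi=x_s/p^{r_1}$. The $\SL_2(\F_p)$-cover of $\B$ parameterizing bases of $E[p]$ with a given Weil pairing reduces to a connected finite \'etale cover of the $\xi$-line.
\end{lemma}
\begin{proof}
In the series $[p](Z)=pZ+\cdots$, the coefficient of $Z^i$ is divisible by $p$ if $p\nmid i$, and lies in $(p,x_s)$ if $i<p^2$. The coefficient of $Z^p$ is a unit times $x_s$ modulo $p$, and that of $Z^{p^2}$ is a unit. Substitute $Z=p^{1/(p^2-1)}z$. After scaling, the equation $[p](Z)=0$ reduces to $z+b_1\xi z^p+b_2z^{p^2}=0$ with $b_1b_2\ne0$. This is finite \'etale over the $\xi$-line. Its non-zero solutions form an irreducible curve, so the monodromy group is transitive on non-zero vectors of $\F_p^2$. The affine line has no non-trivial connected \'etale Galois cover of degree prime to $p$, so the group contains a transvection. It is therefore all of $\SL_2(\F_p)$.
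\end{proof}

\begin{proof}[Proof of Proposition~\ref{uncertain}]
Each alternative implies \eqref{short}, because $|f|_{r_0}\le C|f|_r$ and $|f^{[p]}|_{(1-r)/p}\le C|f|_{r_0}$.

Choose $s'$ at which $f$ has a term of degree at least $-\mu$ that is dominant at $r_0$. For a suitable $s$, the map $(E,D)\mapsto E/D$ identifies the space of pairs with $E$ in the disc $\D=\{v(x_s)\ge1-r\}$ with the annulus $(1-r)/p\le v(x_{s'})\le r$. The circle $v(x_{s'})=r_0$ is the preimage of $\B$. On this annulus consider the functions
$$g(E,D)=\pi_D^*f(E/D),\qquad F=\sum_{D'}g(E,D'),\qquad h=g-\frac F{p+1},\qquad u=F-g .$$
We write $|\cdot|_y$ for their norms on the circle $v(x_{s'})=y$, and scale $f$ so that $|g|_{r_0}=1$. Then $|F|_{r_0}\le1$. On the circles with $y>r_0$ the subgroup $D$ is canonical, so $u=pUf(E)$ there. For $y\ge r_0$ the norm $|F|_y$ is non-decreasing, because $F$ is a function on $\D$.

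We first dispose of two degenerate cases. If $|F|_{r_0}<1$, then $|u|_y=|g|_y$ for $y$ near $r_0$. The right derivative of $\log|g|_y$ at $r_0$ is at least $-\mu-|k|$, so $|u|_r\ge c$ by convexity. If $|h|_{r_0}<|p|$, then $|F|_{r_0}=1$, and $u=pF/(p+1)-h$ gives $|u|_y=|pF|_y$ for $y$ near $r_0$. So $|u|_r\ge|p|$, again by convexity. In both cases the first alternative holds. We may therefore assume that $|F|_{r_0}=1$ and $|h|_{r_0}\ge|p|$.

Let $Y\to\D$ be the $\SL_2(\F_p)$-cover of bases of $E[p]$, and let $g_0,\dots,g_p$ be the conjugates of $g$ on $Y$. Let $\|\cdot\|$ be the supremum norm over the preimage of $\B$. It is invariant under $\SL_2(\F_p)$. By Lemma~\ref{cover} it is multiplicative, and equals the Gauss norm of the expansion in $\xi$ on any residue disc above $|\xi|<1$. In characteristic zero, the permutation representation on $\mathbb P^1(\F_p)$ is the sum of two non-isomorphic irreducible representations. Their images here are generated by $F$ and by $h$. The group algebra maps onto the product of their endomorphism algebras, so our assumption gives
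$$\Bigl\|\sum b_ig_i\Bigr\|\ge c\max|b_i|\qquad(b_i\in\Cp).$$
Take $\max|b_i|=1$. The product of the conjugates of $\sum b_ig_i$ is a function on $\D$. Its norm is at least $c$ on $\B$ and at most $(C|f|_r)^{\#\SL_2(\F_p)}$ on $\D$. By the theory of Newton polygons it has at most $CJ$ zeros in $\B$. Hence the expansion of $\sum b_ig_i$ in $\xi$ attains its Gauss norm at an index at most $CJ$. By Lemma~\ref{wronskian}, the Wronskian $W$ of the $g_i$ with respect to $\xi$ satisfies $\|W\|\ge J^{-C}$.

On the other hand, $W$ is analytic on $Y$, so $|W|$ attains its maximum on some component of the preimage of the circle $v(x_s)=1-r$. On that component, number the subgroups so that $D_0$ is canonical. Then $g_1+\dots+g_p=pUf(E)$, and $g_i-Uf(E)=\pi_{D_i}^*f^{[p]}(E/D_i)$ for $i\geq1$. So up to sign $W$ is the Wronskian of
$$g_0,\qquad pUf,\qquad \pi_{D_i}^*f^{[p]}(E/D_i)\quad(2\le i\le p).$$
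These functions are bounded by $C|f|_r$, $|Uf|_{1-r}$ and $C|f^{[p]}|_{(1-r)/p}$ respectively. Our annulus is \'etale over $\D$, so $d/d\xi$ is a unit times $d/dx_{s'}$, and the first $p$ derivatives satisfy the same bounds up to constants. This proves \eqref{long}.
\end{proof}

\section{The Hecke operators on the supersingular annuli}

For $t\in\T\otimes\Cp$ and $0<r<1$, let $\|t\|_r$ be the norm of $t$ on $\LL_r$. Write
$$te_{s,n}=\sum_{s',l}t_{s,s',l}(n)\,e_{s',n+l},\qquad\text{so that}\qquad \|t\|_r=\sup_{s,s',l,n}|t_{s,s',l}(n)|\,p^{lr}.$$
In particular $\log\|t\|_r$ is convex in $r$, and hence continuous, unless $t$ acts as zero. Put $P=p^2-1$.

\begin{lemma}\label{mahler}
Let $t\in\T$ and $n_0\in\Z$. Then $t_{s,s',l}(n_0+Pu)=\sum_{i\ge0}b_i\binom ui$ for $u\in\Z$, where $|b_i|\,p^{lr}\le Cp^{-i\min\{r,1-r\}}$. The series $\sum_lt_{s,s',l}(n)e_{s',l}\in\LL_r$ extends to a continuous function of $n\in\Z/P\Z\times\Z_p$. We have $\|t\|_r\le C$, and this norm is attained on $M[r]$.
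\end{lemma}
\begin{proof}
On each disc, $t$ is a combination of pullbacks $\gamma^*$ by isogenies of degree prime to $p$, with coefficients in $|\Delta|^{-1}\Ot$. Such an isogeny acts through an automorphism of the formal group. So $\gamma^*x_{s'}$ is a power series in $x_s$ over $W(\F_{p^2})$, with constant term divisible by $p$ and linear term a unit. Thus $\gamma^*x_{s'}=\zeta x_s(1+\eta)$ with $\zeta^P=1$ and $|\eta|_r\le p^{-\min\{r,1-r\}}$. The trivialisation of $\omega$ is multiplied by a unit. The first three assertions now follow from the binomial expansion of $((1+\eta)^{-P})^u$. By continuity, the norm is attained on $e_{s,n}$ for arbitrarily large $n$, and hence on some $\phi_{s,n}$.
\end{proof}

We shall also need to vary the weight. Let $G$ be the level one Eisenstein series $E_w$, where $w=p-1$ if $p\ge5$ and $w=4$ otherwise. It is congruent to a power of a local lift of the Hasse invariant modulo $p$ (modulo $8$ if $p=2$). So $G$ has no zeros on $X[r_0]$, and $|\gamma^*G/G-1|_{r_0}<1$. For small $\sigma\in\Cp$, the overconvergent forms of weight $x\mapsto x^k(x^w)^\sigma$ are the products of $G^\sigma$ with those of weight $k$ (see \cite[\S B4]{Col}). These weights fill a neighbourhood of $k$. After division by $G^\sigma$, the operator $t$ becomes the operator $t^{(\sigma)}$ obtained by replacing each $\gamma^*$ by $(\gamma^*G/G)^\sigma\gamma^*$. Therefore
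\begin{equation}\label{twist}
\|t^{(\sigma)}-t\|_{r_0}\to0\qquad\text{as }\sigma\to0 .
\end{equation}
Likewise $U$ becomes $F\mapsto U((G/VG)^\sigma F)$. For small $\sigma$ the multiplier is analytic on $X[r_0/p]$, so an overconvergent eigenvector with non-zero eigenvalue lies in $M[r_0]$, as in \cite[\S3]{BC}.

Next we show that $\|t\|_r$ is nearly attained on a large space. We use an estimate of Remez--Cartan type.

\begin{lemma}\label{remez}
Let $Q\in\Cp[u]$ have degree at most $d$, with $|Q(u)|\le|Q(0)|=1$ for $u\in\Z_p$. Let $a\ge1$ be an integer, and put $d'=dp^{1-a}$. Among any $L$ consecutive integers $u$, at least $L/2-d'$ satisfy $|Q(p^au)|\ge p^{-2d'}$.
\end{lemma}
\begin{proof}
For an integer $b\geq0$, let $n(b)$ be the number of roots $z$ of $Q$ with $v(z)\ge b$, and put $\Phi(b)=\sum_z\max\{v(z)-b,0\}$. For $u\in\Z_p$ we have
$$\log|Q(p^bu)|=\Phi(b)-\sum_{v(z)\ge b}v(u-z/p^b).$$
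Each term of the sum has mean at most $1/(p-1)$ over $\Z_p$, so $(p-1)\Phi(b)\le n(b)$. Also $n(b)\le\Phi(b-1)-\Phi(b)$ for $b\geq 1$. Hence $\Phi(b)\le\Phi(b-1)/p$ and $\Phi(0)\le d$, which gives $n(a)\le\Phi(a-1)\le d'$.

For each of these $n(a)$ roots, discard one of our integers $u_z$ nearest to $z/p^a$. The remaining integers satisfy $v(u-z/p^a)\le v(u-u_z)$, and the sum of $v(u-u_z)$ over them is at most $L$. So the sum of $-\log|Q(p^au)|$ over them is at most $d'L$, and the lemma follows.
\end{proof}

\begin{lemma}\label{rank}
Let $I\subset(0,1)$ be a compact interval of positive length. Let $t\in\T$ satisfy $\|t\|_{1/2}=p^{-A}$ with $A$ sufficiently large. Then $\log\|t\|_r$ has slopes $O(A)$ on $I$. Moreover, there exist $r\in I$ and a subspace $Z\subset V_{\lfloor A^3\rfloor}$ of dimension at least $cA^{9/4}$ such that
$$|tz|_r\ge p^{-C\sqrt A}\,\|t\|_r\,|z|_r\qquad(z\in Z).$$
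\end{lemma}
\begin{proof}
The convex function $\alpha(r)=\log\|t\|_r$ lies between $-2A-C$ and $C$ on $(0,1)$, which bounds its slopes on $I$. Take a rational $\eta\asymp A^{-1/4}$. The second differences of $\alpha$ along a grid of step $\eta$ in $I$ sum to $O(A\eta)$. So for some $r\in I$ we have
$$\alpha(r+\eta)-2\alpha(r)+\alpha(r-\eta)\le C\sqrt A .$$
Suppose that $|t_{s,s',l}(n)|\,p^{lr}\ge p^{-B}\|t\|_r$, where $B=O(\sqrt A)$. Then
$$\alpha(r)-\alpha(r-\eta)-B\le l\eta\le\alpha(r+\eta)-\alpha(r)+B .$$
Thus $l$ lies in an interval $K$ of length $O(A^{3/4})$ which does not depend on $n$.

Choose $s,s',l,n_0$ attaining $\|t\|_r$. By Lemma~\ref{mahler}, the function $t_{s,s',l}(n_0+Pu)/t_{s,s',l}(n_0)$ agrees on $\Z_p$, to within $p^{-A}$, with a polynomial $Q(u)$ of degree $O(A)$. Apply Lemma~\ref{remez} with $p^a\asymp\sqrt A$. We obtain at least $cA^{5/2}$ integers $n\in[A^3/2,A^3]$, all congruent modulo $p^a$, such that $|te_{s,n}|_r\ge p^{-B}\|t\|_r|e_{s,n}|_r$ with $B=O(\sqrt A)$. The dominant terms of $te_{s,n}$ have degrees in $n+K$. We can choose $cA^{9/4}$ of these integers for which the intervals $n+K$ are disjoint, and then the $te_{s,n}$ are orthogonal in $\LL_r$. Let $Z$ be the span of the corresponding $\phi_{s,n}$. The errors $|\phi_{s,n}-e_{s,n}|_r\le p^\mu$ are smaller than $p^{-B}|e_{s,n}|_r$, so $Z$ has the required property.
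\end{proof}

\section{Strategy of the proof.}

An eigenform as in Theorem~\ref{main}(iii) has eigenvalues bounded by $\|\cdot\|_{r_0}$, and so does a limit of finite slope eigenforms. We have to show that this bound implies both properties. For $t\in\T$ put
$$\|t\|_*=\sup\{|a_1(tf)|:f\in M[r_0]^\Delta,\ |f|_{r_0}\le1\}.$$
The following comparison is the heart of the paper.

\begin{theorem}\label{norms}
Let $t\in\T$ and $\|t\|_{1/2}=p^{-A}$. As $A\to\infty$ we have, uniformly in $t$,

(a) $\|t\|_r\le p^{-A+o(A)}$ for all $r\in[r_0,r_1]$, and

(b) $\|t\|_*\ge p^{-A+o(A)}$.
\end{theorem}

Part (b) says that the norm of a Hecke operator can be read off from one Fourier coefficient. In Section~\ref{limits} we dualise it to turn a bounded system of eigenvalues into an overconvergent form. Part (a) says that the matrix of $t$ is concentrated near the diagonal. In Section~\ref{converse} we use it to produce idempotents, and hence classical eigenforms.

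\section{The norm of a Hecke operator}

We first show that the norm of $t$ is nearly attained on a form for which \eqref{short} is nearly an equality.

\begin{lemma}\label{witness}
Let $I\subset(r_0,r_1)$ be a compact interval of positive length, and let $t$ and $A$ be as in Lemma~\ref{rank}. There exist $r\in I$, an integer $j\in[A^2,A^3]$ and $f\in V_j$ with $|f|_{r_0}=1$ such that
$$|Uf|_{1-y}\le p^{-j(y-r_0)+o(A)}\quad(r_0<y<r_1),\qquad |tf|_r\ge\|t\|_r\,p^{j(r-r_0)+o(A)} .$$
\end{lemma}
\begin{proof}
Take $r$ and $Z$ from Lemma~\ref{rank}. For $2\le i\le j$, let $\Lambda(i,j)$ be the space of $f\in V_j$ such that $Uf$ has no terms of degree in $[-\mu,i)$. Its dimension is at least $S(j-i)-C$. Suppose that $f\in\Lambda(i,j)$ and $|f|_{r_0}=1$. Then $|Uf|_{y}\le C$ for all $y<r_1$. So \eqref{vanish}, and then \eqref{short}, give
\begin{equation}\label{extremal}
|Uf|_{1-y}\le Cp^{-i(y-r_0)},\qquad |f|_r\ge j^{-C}p^{i(r-r_0)} .
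\end{equation}
A term of $f$ of degree $n$ has size at most $p^{n(r-r_0)}$ at $r$. Hence the terms dominant at $r$ have degrees in $[i-C\log j,j]$.

Fill $[A^2,A^3]$ with intervals $[i,j]$ of length $\lfloor A^{9/10}\rfloor$, separated by gaps whose length is a large constant times $\log A$. The corresponding spaces $\Lambda(i,j)$ are orthogonal for $|\cdot|_r$, since their dominant terms lie in disjoint ranges. Their sum has codimension $O(A^{21/10}\log A)$ in $V_{\lfloor A^3\rfloor}$. As $21/10<9/4$, it contains a non-zero $z\in Z$. By orthogonality, some non-zero component $f$ of $z$ satisfies $|tf|_r\ge p^{-C\sqrt A}\|t\|_r|f|_r$. Now rescale $f$, and use \eqref{extremal} together with $j-i=o(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{norms}]
Put $\alpha(y)=\log\|t\|_y$. Note that the form $f$ of Lemma~\ref{witness} satisfies $|f|_y\le p^{j(y-r_0)}$ for $y\geq r_0$.

(a) Fix a small $\eta>0$. Apply Lemma~\ref{witness} with $I=[r_0+\eta,r_0+2\eta]$, and put $g=tf$. Since $t$ commutes with $U$,
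$$|g|_{1/2}\le p^{-A+j\delta},\qquad |Ug|_{1/2}\le p^{-A-j\delta+o(A)} .$$
If $|g|_{r_0}\ge p^{-A}$, then \eqref{short} applies at radius $1/2$ with $J=O(A^3)$. So in any case $|g|_{r_0}\le p^{-A+o(A)}$. Convexity gives $|g|_r\le p^{-A+j(r-r_0)+o(A)}$, and hence $\alpha(r)\le-A+o(A)$. The slopes of $\alpha$ on $[r_0,r_1]$ are $O(A)$ and $\eta$ is arbitrary, so $\alpha(r_0)\le-A+o(A)$.

For $y<r_1$ we have $t=UtV$ on $M[y]$, so $\alpha(y)\le\alpha(y/p)+C$. Letting $y\to r_1$ gives $\alpha(r_1)\le\alpha(r_0)+C$. Part (a) follows by convexity.

(b) Now take $I=[\frac12-\frac\delta2,\frac12+\frac\delta2]$, and again put $g=tf$. By (a) and convexity, $\alpha(r)\ge2\alpha(1/2)-\alpha(1-r)\ge-A+o(A)$. Thus
$$\log|g|_y\le-A+j(y-r_0)+o(A)\qquad(r_0\le y\le r_1),$$
with equality at $y=r$. By convexity, equality also holds at $y=r_0$. Moreover, (a) gives $|Ug|_{1-r}\le p^{-A-j(r-r_0)+o(A)}$. As $j\ge A^2$, the first alternative of Proposition~\ref{uncertain} fails for $g$. So \eqref{long} holds, and yields
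$$|g^{[p]}|_{(1-r)/p}\ge p^{-A+o(A)} .$$
But $|g^{[p]}|_y\le C|g|_{r_0}=p^{-A+o(A)}$ for all $y<r_0$, and $(1-r)/p$ is bounded away from $r_0$. A last use of convexity gives $|g^{[p]}|_0\ge p^{-A+o(A)}$. Finally, $g$ has level $N$, so
$$|g^{[p]}|_0=\sup_{p\nmid n}|a_n(g)|=\sup_{p\nmid n}|a_1(tT_nf)|\le C\|t\|_* .\qedhere$$
\end{proof}

\section{Limits overconverge as far as they can.}\label{limits}

Call an $\Ot$-algebra homomorphism $\lambda:\T\to\Cp$ \emph{bounded} if $|\lambda(t)|\le\|t\|_{r_0}$ for all $t\in\T$.

\begin{lemma}\label{bounded}
If $f$ satisfies (i) or (iii) of Theorem~\ref{main}, then $\lambda:T_n\mapsto a_n$ is bounded.
\end{lemma}
\begin{proof}
In case (i), for large $i$ the form $f_i/G^{\sigma_i}$ is an eigenvector of $t^{(\sigma_i)}$ in $M[r_0]$, where $\sigma_i\to0$. Now use \eqref{twist}. In case (iii) we have $|\lambda(t)|\le\|t\|_r$ for all $r<r_0$, and $\|t\|_r$ is continuous in $r$.
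\end{proof}

\begin{prop}\label{necessity}
If $\lambda$ is bounded, then $\sum_{p\nmid n}\lambda(T_n)q^n$ is an eigenform in $M[r]^\Delta$ for every $r<r_0$.
\end{prop}
\begin{proof}
Fix $0<\eps<1$; in this proof the constants may depend on $\eps$. Theorem~\ref{norms}, applied to $t$ times a fixed power of $p$, gives $|\lambda(t)|\le C\|t\|_*^{1-\eps}$ for all $t\in\T$. Let $t_1,t_2,\dots$ be the monomials in the $T_n$. By homogeneity, for every integer $B\ge1$ and every finite sum $t=\sum b_it_i$ with $b_i\in\Cp$, we have
\begin{equation}\label{dual}
|\lambda(t)|\le Cp^{\eps B}\max\{\|t\|_*,\ p^{-B}\max|b_i|\}.
\end{equation}
Choose $j>\mu+B/r_0$. Subtracting $\sum_{n>j}c_{s,n}\phi_{s,n}$ from a form in the unit ball of $M[r_0]$ gives a form in $V_j$, and changes it by at most $p^{-B}$ in the norm $|\cdot|_0$. After averaging over $\Delta$, we see that \eqref{dual} remains true if $\|t\|_*$ is computed on the finite-dimensional space $V_j^\Delta$. By duality of lattices in $\Cp^m$, for each $m$ there is $g\in V_j^\Delta$ with
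\begin{equation}\label{approx}
|g|_{r_0}\le Cp^{\eps B},\qquad |a_1(t_ig)-\lambda(t_i)|\le Cp^{-(1-\eps)B}\quad(i\le m).
\end{equation}
On $V_j^\Delta$ we have $\sup_i|a_1(t_ig)|=|g^{[p]}|_0$. By Cramer's rule there is an $m_0$ such that each functional $a_1\circ t_i$ on this space is a combination of the first $m_0$, with coefficients of absolute value at most $p$. Let $g_B$ solve \eqref{approx} for $m=m_0$. Comparing it with the solutions for larger $m$ shows that $g_B$ satisfies \eqref{approx} for all $i$, with $pC$ in place of $C$.

The difference $g_{B+1}^{[p]}-g_B^{[p]}$ therefore has norm at most $Cp^{-(1-\eps)B}$ at radius $0$, and at most $Cp^{\eps B}$ at every radius $y<r_0$. By convexity, the $g_B^{[p]}$ converge in $M[r]$ for $r<(1-\eps)r_0$. Their limit $f$ satisfies $Uf=0$ and $a_1(tf)=\lambda(t)$ for all $t\in\T$. So $f$ is an eigenform with the stated $q$-expansion. As $\eps$ is arbitrary, we are done.
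\end{proof}

\section{There is no other obstruction.}\label{converse}

Let $\A$ be the completion of the image of $\T\otimes\Cp$ for the norm $\|\cdot\|=\max\{\|\cdot\|_{r_0},\|\cdot\|_{r_1}\}$. It is a commutative Banach algebra acting faithfully on $\LL_r$ for $r_0\le r\le r_1$. Let $\rho$ be its spectral seminorm. Applying Theorem~\ref{norms}(a) to the powers of a small multiple of $y$, we find
\begin{equation}\label{radius}
\rho(y)=\lim_{n\to\infty}\|y^n\|_{1/2}^{1/n}
\end{equation}
for $y\in\T\otimes\Cp$. Both sides are continuous seminorms, so this holds on all of $\A$.

Let $\Sigma$ be the Berkovich spectrum of $\A$. Recall that $\rho(y)=\max_\Sigma|y|$, and that every open and closed subset of $\Sigma$ is the support of an idempotent of $\A$ \cite[Theorems~1.3.1 and~7.4.1]{Ber}.

\begin{prop}\label{nodiscs}
For every $t\in\T$ and $R>0$, the space $\Sigma$ is covered by finitely many sets $\{|t-a|\le R\}$ with $a\in\Cp$.
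\end{prop}
\begin{proof}
This is clear for $R=1$. Distinct discs of equal radius are disjoint, so the members of any such cover are open and closed. By induction it therefore suffices to prove the following claim: if $e\in\A$ is an idempotent and $z\in e\A$ has $\rho(z)\le1$, then the support of $e$ is covered by finitely many sets $\{|z-a|\le p^{-\delta/(6S)}\}$. We work in the algebra $e\A$.

Let $L$ be a large integer, and put $d=S(2L+1)$. By counting dimensions, for each $(s,n)$ there is a polynomial $Q$ of degree at most $d$ and Gauss norm $1$ such that $Q(z)e_{s,n}$ has no terms of degree in $[n-L,n+L]$. Bounding the higher terms at radius $r_1$ and the lower terms at radius $r_0$ gives
$$|Q(z)e_{s,n}|_{1/2}\le p^{-\delta L}\|Q(z)\|\,|e_{s,n}|_{1/2}.$$
As $\rho(z)\le1$, we have $\|Q(z)\|\le p^{o(L)}$ uniformly in $Q$. Fix $L$ so large that the right side is at most $\theta|e_{s,n}|_{1/2}$, where $\theta=p^{-\delta L/2}$. The continuity statement of Lemma~\ref{mahler} passes to $\A$, so the same $Q$ works in a neighbourhood of $n$. By compactness, finitely many polynomials $Q_1,\dots,Q_m$ suffice for all $(s,n)$.

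Put $\Pi=\prod_iQ_i(z)$ and $\Pi_i=\prod_{i'\ne i}Q_{i'}(z)$. Testing on the basis $e_{s,n}$ shows that $\|y\Pi\|_{1/2}\le\theta\max_i\|y\Pi_i\|_{1/2}$ for all $y$. Apply this $n$ times to $(y\Pi)^n$, take $n$-th roots, and use commutativity and \eqref{radius}. We obtain
$$\rho(y\Pi)\le\theta\max_i\rho(y\Pi_i).$$
Let $\Omega$ be the part of the support of $e$ where $\min_i|Q_i(z)|\le\theta$. If $\rho(y\Pi)>0$, there is a point at which $|y\Pi_i|\ge\rho(y\Pi)/\theta$ for some $i$. At that point $|Q_i(z)|\le\theta$ and $|y|\ge\rho(y\Pi)$. So $\rho(y\Pi)\le\sup_\Omega|y|$ for all $y$. Replacing $y$ by its powers, we see that $|y|\le\sup_\Omega|y|$ wherever $\Pi\ne0$. The zeros of $\Pi$ lie in $\Omega$, so this holds on the whole support of $e$.

On $\Omega$, the function $z$ takes values in the union of the closed discs of radius $\theta^{1/d}$ about the roots of the $Q_i$. A finite union of closed discs is defined by polynomial inequalities $|y(z)|\le1$. Hence $z$ takes values in this union on the whole support of $e$. Since $\theta^{1/d}\le p^{-\delta/(6S)}$, the claim follows.
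\end{proof}

\begin{prop}\label{sufficiency}
Let $\lambda$ be bounded, let $t_1,\dots,t_m\in\T$, and let $R>0$. For every sufficiently large $a$, there is a classical eigenform on $\Gamma_1(N)$ of weight $k+wp^a$ whose eigenvalues $\lambda'$ satisfy $|\lambda'(t_i)-\lambda(t_i)|<2R$ for all $i$.
\end{prop}
\begin{proof}
Replacing $t_i$ by $t_i-\lambda(t_i)$, we may assume that $\lambda(t_i)=0$. The subset of $\Sigma$ where all $|t_i|\le R$ contains $\lambda$, and is open and closed by Proposition~\ref{nodiscs}. Let $e\ne0$ be its idempotent, and choose $n$ with $\|et_i^n\|<(2R)^n$ for all $i$. Any $y\in\T\otimes\Cp$ close enough to $e$ satisfies
\begin{equation}\label{idem}
\|y\|_{r_0}\ge1,\qquad \|y^2-y\|_{r_0}<1,\qquad \|yt_i^n\|_{r_0}<(2R)^n .
\end{equation}
The spaces $G^{-p^a}H^0(X_{\Cp},\omega^{k+wp^a})$ increase with $a$. Their union is dense in $M[r_0]$, because $G$ vanishes somewhere in each disc removed from $X$ to form $X[r_0]$. So by Lemma~\ref{mahler} and \eqref{twist}, for large $a$ the three inequalities \eqref{idem} hold for the operators of weight $k+wp^a$ on the $a$-th space, with the norm $|\cdot|_{r_0}$.

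On this finite-dimensional space, the first two inequalities and the identity $y^{j+1}-y^j=y^{j-1}(y^2-y)$ show that all positive powers of $y$ have the same norm. So $y$ has an eigenvalue of absolute value $1$. Choose a simultaneous Hecke eigenform in the corresponding eigenspace. It is $\Delta$-invariant, because $y$ does not kill it. The third inequality gives $|\lambda'(t_i)|<2R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Condition (ii) implies (i) by $p$-stabilisation. By Lemma~\ref{bounded}, each of (i) and (iii) implies that $\lambda$ is bounded. This in turn implies (iii) by Proposition~\ref{necessity}, and (ii) by Proposition~\ref{sufficiency}. Finally, boundedness is a closed condition, and by Proposition~\ref{nodiscs} it confines each $\lambda(T_n)$ to a compact subset of $\Cp$.
\end{proof}

\section{The classical limits}

Recall that the canonical subgroup $H_a$ of order $p^a$ exists over $X[r]$ when $r<r_0/p^{a-2}$ \cite[\S3]{Bu}. So classical forms on $\Gamma_1(N)\cap\Gamma_0(p^a)$ are $r$-overconvergent for these $r$. For newforms of deep level, no larger radius is possible.

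\begin{lemma}\label{deep}
A newform $f$ on $\Gamma_1(N)\cap\Gamma_0(p^t)$ with $t\ge3$ is not $r$-overconvergent for any $r>r_0/p^{t-2}$.
\end{lemma}
\begin{proof}
Suppose that it is. We may assume that $r<r_0/p^{t-3}$, so that $H_{t-1}$ exists. We work over $\Q_p$, without the auxiliary level structure. Let $Z$ be the degree $p$ cover of the locus $v(E)\le r$ which parameterizes cyclic subgroups of order $p^t$ containing $H_{t-1}$. Over the Tate curve, these subgroups are $\mu_{p^t}$ and the groups $\langle\zeta_{p^t}^bq^{1/p}\rangle$ for $b\in\F_p^\times$. The latter are Galois conjugate to one another. The geometric connected component $Z^0$ of $Z$ containing $\infty$ is defined over $\Q_p$, so its degree is $1$ or $p$.

Suppose that the degree is $p$. By analytic continuation, the classical form $f$ agrees on all of $Z$ with the pullback of the overconvergent form $f$. Its trace to level $Np^{t-1}$ therefore has $q$-expansion $pf$. But this trace is zero, since $f$ is new.

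Suppose that the degree is $1$. Then every classical form of level $Np^t$ is $r$-overconvergent. Apply this to $V^{t-2}h^{[p]}$, where $h$ is the normalised cusp form of weight $12$ and level one. We find that $h^{[p]}=U^{t-2}V^{t-2}h^{[p]}$ is $p^{t-2}r$-overconvergent. As $r_0<p^{t-2}r<r_1$ and $Uh^{[p]}=0$, this contradicts \eqref{short}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
Let $k$ be the weight of $f$. If $t\le2$, then $f^{[p]}$ has level $\Gamma_1(N)\cap\Gamma_0(p^2)$, so it satisfies Theorem~\ref{main}(iii), and hence (ii). The convergence in (ii) is uniform in $n$. Indeed, the $p$-adic Hecke algebra away from $Np$ is a finite product of complete Noetherian local rings with finite residue fields~\cite{Em}, so it is topologically finitely generated, and only finitely many primes divide $N$. This proves (a).

Now suppose that finite slope eigenforms $f_i$ of weights $\kappa_i$ converge to $f$ away from $p$. For primes $l\equiv1\bmod N$ other than $p$, we have $\kappa_i(l)=l\,(a_l(f_i)^2-a_{l^2}(f_i))\to l^k$. Finitely many such primes generate $\Z_p^\times$ topologically, so $\kappa_i\to k$. By Theorem~\ref{main}, the form $f^{[p]}$ is $r$-overconvergent for all $r<r_0$. If $t\ge3$ then $f^{[p]}=f$, and this contradicts Lemma~\ref{deep}. This proves (b).
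\end{proof}

\begin{thebibliography}{99}
\bibitem{Ber} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem{Bu} K.~Buzzard, \emph{Analytic continuation of overconvergent eigenforms}, J. Amer. Math. Soc. 16 (2003).
\bibitem{BC} K.~Buzzard and F.~Calegari, \emph{The $2$-adic eigencurve is proper}, Doc. Math., Extra Volume (2006).
\bibitem{Cal} F.~Calegari, \emph{The Coleman--Mazur eigencurve is proper at integral weights}, Algebra Number Theory 2 (2008).
\bibitem{CKW} I.~Chen, I.~Kiming and G.~Wiese, \emph{On modular Galois representations modulo prime powers}, Int. J. Number Theory 9 (2013).
\bibitem{Col} R.~Coleman, \emph{$p$-adic Banach spaces and families of modular forms}, Invent. Math. 127 (1997).
\bibitem{CM} R.~Coleman and B.~Mazur, \emph{The eigencurve}, in Galois representations in arithmetic algebraic geometry, Cambridge Univ. Press, 1998.
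\bibitem{CS} R.~Coleman and W.~Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in Geometric aspects of Dwork theory, de Gruyter, 2004.
\bibitem{DL} H.~Diao and R.~Liu, \emph{The eigencurve is proper}, Duke Math. J. 165 (2016).
\bibitem{DGS} B.~Dwork, G.~Gerotto and F.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies 133, 1994.
\bibitem{DR} B.~Dwork and P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).
\bibitem{Em} M.~Emerton, \emph{$p$-adic families of modular forms}, S\'eminaire Bourbaki, Exp.~1013, Ast\'erisque 339 (2011).
\bibitem{Katz} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, 1973.
\bibitem{Se} J.-P.~Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Lecture Notes in Math. 350, 1973.
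\bibitem{Ye} L.~Ye, \emph{A modular proof of the properness of the Coleman--Mazur eigencurve}, preprint, 2020.
\bibitem{Zhu} Y.~Zhu, \emph{Properness of the cuspidal Hilbert eigenvariety}, arXiv:2610.12605.
\end{thebibliography}

\end{document}
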